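\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\coker}{coker}

\title[Hirschowitz inequalities for principal bundles]{The Hirschowitz inequalities
and Lange's conjecture for principal bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Hirschowitz, a general vector bundle on a curve has a subbundle of given
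rank and degree exactly when the expected dimension of the space of such subbundles is
non-negative. We solve the corresponding problem for every complex reductive group $G$ and
every parabolic subgroup $P$, on any curve of genus at least two. A general $G$-bundle has a
reduction to $P$ of given degree if and only if the degree satisfies one linear inequality
for each parabolic subgroup containing $P$. The largest violation of these inequalities is
the codimension of the locus of bundles that have such a reduction. We also prove Lange's
conjecture for all $G$, find the sharp form of the bound of Holla and Narasimhan, and show
that the space of reductions is irreducible when the inequalities are strict. The proofs
adapt the tangent space method behind the cominuscule Horn recursion.
\end{abstract}

\maketitle

\section*{Introduction}

Subbundles of a vector bundle on a curve, and more generally reductions of a principal
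$G$-bundle to a parabolic subgroup $P$, appear throughout the theory of bundles. They define
stability, they are the sections of ruled surfaces and of flag bundles, they are points of
Quot schemes, and geometric Eisenstein series are built from them~\cite{BG}. A basic question
about them is one of existence:
\[
 \mbox{Which degrees occur among the reductions of a general $G$-bundle?}
\]

For subbundles of vector bundles, the first bounds are due to Nagata~\cite{Na} and to Mukai
and Sakai~\cite{MS}, and the complete answer to Hirschowitz~\cite{Hi}. Lange~\cite{La}
conjectured that every degree allowed by stability occurs in some stable bundle. After partial
results, including~\cite{BL}, this was proved by Russo and Teixidor i Bigas~\cite{RT}, who
also found the dimensions of the resulting strata of the moduli space.

Much less is known for other pairs $(G,P)$. Holla and Narasimhan~\cite{HN} extended Nagata's
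bound to all of them, but their bound is usually far from sharp. Holla~\cite{Ho} gave the
lower bound for general bundles that comes from counting dimensions, and showed that the
spaces of reductions are irreducible in large degree, as Popa and Roth~\cite{PR} had done for
Quot schemes. Choe and Hitching~\cite{CH14,CH15} obtained the sharp bound and the dimensions
of the strata for isotropic subbundles of maximal rank in symplectic and orthogonal bundles.
Hitching and Zamora~\cite{HZ} studied these strata for general $G$, with sharp results for the
Borel subgroup of $GL(3)$.

Our main result answers the question for every $G$ and $P$, over $\C$ and in genus at least
two. The answer is a system of linear inequalities indexed by the smaller flag varieties
$G/Q$ onto which $G/P$ projects. The same inequalities give the dimension of every stratum.
We also prove Lange's conjecture for every $G$, and we prove irreducibility as soon as the
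inequalities are strict. To our knowledge the main result is new already for flags of
subbundles, and the irreducibility for Quot schemes.

The method comes from Schubert calculus. Belkale~\cite{Be} proved the Horn recursion by
turning the non-emptiness of an intersection into a question about tangent spaces. Purbhoo
and Sottile~\cite{PS06,PS08} extended this to the cominuscule flag varieties, where a Levi
subgroup has finitely many orbits on the tangent space. They take the orbit through a general
vector tangent to the intersection. The tangent space to that orbit gives an inequality, and
its stabilizer gives a smaller problem of the same kind.

We follow this plan with two changes. In place of a tangent vector to the space of solutions
we use a second solution. The relevant orbits are then those of $P$ on $G/P$, and these are
finite in number for every $P$. Next, an estimate on slopes shows that in genus at least two
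all of $P$ stabilizes the tangent space to the orbit. The recursion therefore stops after one
step, which is why our inequalities are explicit.

We state the results in the first three sections and prove them in the last.

\section{The classical Hirschowitz bound}

Throughout, $X$ is a smooth connected projective complex curve of genus $g\geq2$. Bundles of
a fixed topological type form a smooth irreducible stack. A property holds for a
\emph{general} bundle if it holds on a dense open substack.

\begin{definition}
Let $V$ be a vector bundle of rank $n$, and let $V'\subset V$ be a subbundle of rank $r$,
where $0<r<n$. Set
\[
  s(V')\ :=\ \deg\Hom(V',V/V')\ =\ r\deg V-n\deg V'\,.
\]
The \emph{Segre invariant} $s_r(V)$ is the least value of $s(V')$.
\end{definition}

By Riemann--Roch, the expected dimension of the space of subbundles at $V'$ is
$s(V')-(g-1)r(n-r)$.

\begin{theorem}[Hirschowitz~\cite{Hi}, Russo--Teixidor i Bigas~\cite{RT}]\label{T:classical}
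Fix $n$, $r$ and $\deg V$, and let $s\equiv r\deg V\pmod n$.

\noindent{\rm(1)} A general $V$ has a subbundle $V'$ of rank $r$ with $s(V')=s$ if and only if
$s\geq(g-1)r(n-r)$.

\noindent{\rm(2)} If\/ $0<s\leq(g-1)r(n-r)$, then the stable bundles with $s_r(V)=s$ form a
non-empty irreducible locus of codimension $(g-1)r(n-r)-s$.
\end{theorem}

The non-emptiness in (2) is Lange's conjecture. Our proofs do not use
Theorem~\ref{T:classical}.

\section{Flags of subbundles}

A flag of subbundles gives shorter flags when some of its members are forgotten, and each of
these has its own expected dimension.

\begin{definition}
The \emph{type} of a flag of subbundles $0=V_0\subsetneq V_1\subsetneq\dotsb\subsetneq V_k=V$
is the list $\lambda$ of the ranks and degrees $(r_i,d_i)$ of the quotients $V_i/V_{i-1}$. Set
\[
  \chi(\lambda)\ :=\ \sum_{i<j}\bigl(r_id_j-r_jd_i-(g-1)r_ir_j\bigr)\,.
\]
A \emph{coarsening} of $\lambda$ is obtained by cutting the list into consecutive blocks and
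adding up each block. We allow $\lambda$ itself, and also the \emph{trivial} coarsening, which
has one block and $\chi=0$.
\end{definition}

\begin{example}\label{Ex:flag}
Let $g=5$, and consider complete flags in a bundle of rank $4$ with
$(d_1,\dotsc,d_4)=(-3,-3,3,3)$. The non-trivial coarsenings have these expected dimensions.
\[
\begin{array}{c|ccccccc}
 \mbox{members kept}&V_1&V_2&V_3&V_1,V_2&V_1,V_3&V_2,V_3&V_1,V_2,V_3\\ \hline
 \chi&0&8&0&4&-2&4&0
\end{array}
\]
Each $V_i$ exists in a general bundle, and the whole flag has expected dimension zero. But the
pair $V_1\subset V_3$ has negative expected dimension.
\end{example}

\begin{theorem}[Hirschowitz inequalities for flags]\label{T:flag}
The bundles that have a flag of type $\lambda$ form an irreducible locus. Its codimension is
the maximum of $-\chi(\mu)$ over all coarsenings $\mu$ of $\lambda$.

If $\chi(\mu)>0$ for every non-trivial coarsening $\mu$, then the flags of type $\lambda$ in a
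general bundle form a smooth irreducible variety of dimension $\chi(\lambda)$.
\end{theorem}

This is the case $G=GL(n)$ of Theorems~\ref{T:main} and~\ref{T:irred} below. In
Example~\ref{Ex:flag} the codimension is $2$.

It follows that the Quot scheme of subsheaves of rank $r$ and fixed degree in a general bundle
of rank $n>r>0$ is irreducible whenever its expected dimension $\chi$ is positive. Indeed,
every component has dimension at least $\chi$, while the subsheaves of colength $j>0$ in their
saturation form a locus of dimension at most $(\chi-nj)+rj<\chi$. So the subbundles are dense.

\section{Principal bundles}

Let $G$ be a connected complex reductive group and $P$ a parabolic subgroup, with Lie algebras
$\fg$ and $\fp$. Fix a maximal torus and a Borel subgroup $H\subset B\subset P$. The stacks
$\Bun_G$ and $\Bun_P$ of principal bundles on $X$ are smooth. Their connected components
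$\Bun_G^c$ and $\Bun_P^d$ are indexed by the \emph{type} $c\in\pi_1(G)$ and the \emph{degree}
$d\in\pi_1(P)$; see~\cite{Hof,Ra}. A degree $d$ determines a degree for each parabolic
subgroup $Q\supseteq P$, which we also call $d$, and for $Q=G$ it determines a type $c$.

A \emph{reduction} of a $G$-bundle $E$ to $P$ is a section $\sigma$ of $E/P\to X$. We also
regard it as a $P$-bundle, and write $\sigma(W)$ for the associated bundle with fibre $W$.
Thus $T_\sigma:=\sigma(\fg/\fp)$ is the pullback of the vertical tangent bundle of $E/P$.

\begin{definition}
For $d\in\pi_1(P)$ and a parabolic subgroup $Q\supseteq P$, let $\delta_Q(d)$ be the degree of
$\sigma(\fg/\fq)$, where $\sigma$ is any $P$-bundle of degree $d$. Set
\[
  \chi_Q(d)\ :=\ \delta_Q(d)-(g-1)\dim G/Q\,.
\]
In particular $\chi_G(d)=0$. Let $Y_P(d)$ be the closure of the image of $\Bun_P^d$ in
$\Bun_G^c$. It is irreducible. Borrowing a term from~\cite{PS06}, we call $d$ \emph{feasible}
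if a general bundle of type $c$ has a reduction of degree $d$.
\end{definition}

The group $\pi_1(P)$ is the cocharacter lattice of $H$ modulo the coroots of the Levi subgroup
of $P$. We choose the sign of this identification so that
$\delta_Q(d)=\sum\langle\alpha,d\rangle$, summed over the positive roots $\alpha$ that are not
roots of the Levi subgroup of $Q$. The sum of these roots is a strictly positive combination
of the fundamental weights that belong to the maximal parabolic subgroups containing $Q$.

\begin{theorem}[Hirschowitz inequalities for principal bundles]\label{T:main}
For every $d\in\pi_1(P)$,
\begin{equation}\label{Eq:codim}
  \codim Y_P(d)\ =\ \max_{P\subseteq Q\subseteq G}\bigl(-\chi_Q(d)\bigr)\,.
\end{equation}
In particular, $d$ is feasible if and only if
\[
  \delta_Q(d)\ \geq\ (g-1)\dim G/Q
\]
for every parabolic subgroup $Q\supseteq P$.

Moreover, let $Q$ be maximal among the subgroups that attain the maximum in~\eqref{Eq:codim}.
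Then $Y_P(d)=Y_Q(d)$, and a general member of this locus has exactly one reduction to $Q$ of
degree $d$.
\end{theorem}

Following Ramanathan~\cite{Ra}, a $G$-bundle is \emph{stable} if $\deg T_\sigma>0$ for every
reduction $\sigma$ to a maximal proper parabolic subgroup, and \emph{semistable} if
$\deg T_\sigma\geq0$ for all these. Both conditions are open.

\begin{theorem}[Lange's conjecture for principal bundles]\label{T:Lange}
A general member of\/ $Y_P(d)$ is stable if and only if $\delta_Q(d)>0$ for every maximal
proper parabolic subgroup $Q\supseteq P$. It is semistable if and only if $\delta_Q(d)\geq0$
for all these $Q$.
\end{theorem}

The \emph{Segre invariant} $s_P(E)$ is the least degree of $T_\sigma$ over all reductions
$\sigma$ of $E$ to $P$. The bound of Holla and Narasimhan is $s_P(E)\leq g\dim G/P$.

If $P$ is maximal, with omitted simple root $\alpha$, then the degrees of type $c$ form a
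coset of $\Z\alpha^\vee$. The map $\delta_P$ identifies this coset with a residue class $R_c$
modulo $\delta_P(\alpha^\vee)$, which is the Fano index of $G/P$.

\begin{corollary}[Segre strata]\label{C:Segre}
The largest value $s_{\max}$ of $s_P$ on bundles of type $c$ is the least value of
$\delta_P(d)$ over the feasible degrees $d$ of type $c$, and a general bundle attains it.

If $P$ is maximal, then $s_{\max}$ is the least member of $R_c$ that is at least
$(g-1)\dim G/P$. For each $s\in R_c$ with $0<s<s_{\max}$, the stable bundles with $s_P(E)=s$
form a non-empty irreducible locus of codimension $(g-1)\dim G/P-s$. A general one has exactly
one reduction with $\deg T_\sigma=s$.
\end{corollary}

\begin{example}
A general $Sp(2n)$-bundle has an isotropic subbundle of rank $k$ and degree $-a$ if and only
if
\[
  (2n-k+1)\,a\ \geq\ (g-1)\Bigl(2k(n-k)+\binom{k+1}{2}\Bigr)\,.
\]
For $k=n$ this reads $2a\geq n(g-1)$, in agreement with~\cite{CH14}.

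The adjoint variety of $E_8$ has dimension $57$ and index $29$. In genus two, the bound
of~\cite{HN} for it is $114$, while $s_{\max}=58$.
\end{example}

\begin{theorem}[Irreducibility]\label{T:irred}
Suppose that $\chi_Q(d)>0$ for every proper parabolic subgroup $Q\supseteq P$. Then the
reductions of degree $d$ of a general bundle form a smooth irreducible variety of dimension
$\chi_P(d)$.
\end{theorem}

Strictness cannot be dropped. When $\chi_P(d)=0$ and $G=GL(2)$, it is classical that a general
bundle has $2^g$ reductions of degree $d$.

\section{The geometry of the proof}

We first express the codimension of $Y_P(d)$ through tangent spaces. We then prove a lemma on
sections that lie in a single orbit, and deduce the three theorems from it.

Write $\mu_{\max}$ and $\mu_{\min}$ for the largest slope of a subbundle and the smallest
slope of a quotient bundle. Vanishing of $H^1$ passes to quotients, and vanishing of $H^0$ to
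subbundles. So for non-zero vector bundles $A$ and $N$, Riemann--Roch gives
\begin{equation}\label{Eq:slopes}
\begin{aligned}
  H^1(A)=0\ &\Longrightarrow\ \mu_{\min}(A)\geq g-1\,,\\
  H^0(N)=0\ &\Longrightarrow\ \mu_{\max}(N)\leq g-1\,.
\end{aligned}
\end{equation}
In characteristic zero a tensor product of semistable bundles is
semistable~\cite[Ch.~3]{HL}, and hence
\begin{equation}\label{Eq:tensor}
  \mu_{\max}(\Hom(A,N))\ =\ \mu_{\max}(N)-\mu_{\min}(A)\,.
\end{equation}

\subsection{Tangent spaces}\label{S:tangent}

A family of principal bundles over a smooth base is \emph{complete} if its Kodaira--Spencer map
is everywhere surjective. Equivalently, the base is smooth over the stack of bundles. Fix a
complete family of $G$-bundles of type $c$ over a smooth irreducible variety $S$, some member
of which has a reduction of degree $d$. Codimensions in $\Bun_G^c$ may be computed in $S$.

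Let $M:=S\times_{\Bun_G}\Bun_P^d$ be the scheme of reductions of degree $d$ of members of the
family, with projection $\pi\colon M\to S$. It is open in a relative Hilbert scheme, and it is
of finite type because $G/P$ has ample anticanonical bundle. It is smooth over $\Bun_P^d$.
Thus $M$ is smooth, and it carries a complete family of $P$-bundles. The sequence
$0\to\sigma(\fp)\to\ad E\to T_\sigma\to0$ gives
\begin{equation}\label{Eq:dpi}
  \ker d\pi_\sigma\ =\ H^0(T_\sigma)\qquad\mbox{and}\qquad
  \coker d\pi_\sigma\ =\ H^1(T_\sigma)\,.
\end{equation}
In particular, $M$ has pure dimension $\dim S+\chi_P(d)$.

Let $Y\subset S$ be the closure of the image of a component of $M$, and let $M_Y$ be the union
of the components whose images have closure $Y$. By generic smoothness, there is a smooth
dense open set $Y^\circ\subset Y$ whose preimage $M^\circ\subset M_Y$ is smooth over
$Y^\circ$. By~\eqref{Eq:dpi},
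\begin{equation}\label{Eq:h1}
  \codim Y\ =\ h^1(T_\sigma)\qquad\mbox{for all }\sigma\in M^\circ.
\end{equation}

\subsection{The tangent space to an orbit}

Let $P$ act on a smooth projective variety $W$. Let $\mathcal F$ be a complete family of
$P$-bundles over a smooth irreducible variety $Z$, and let $\tau$ be a section of
$\mathcal F(W)$ over $Z\times X$. For $z\in Z$, let $\Theta$ be the pullback by $\tau_z$ of
the vertical tangent bundle. The action of $P$ gives a map
$\rho\colon\mathcal F_z(\fp)\to\Theta$. Let $I\subset\Theta$ be the subbundle that is the
saturation of its image.

\begin{lemma}\label{L:orbit}
Suppose that $\tau$ takes values in a single orbit $O\subset W$ on a dense open subset of
$Z\times X$. Then the following hold for general $z\in Z$.

\noindent{\rm(1)} $H^1(I)=0$.

\noindent{\rm(2)} Along an arc through $z$ on which $\mathcal F$ is constant, the derivative
of $\tau$ at $z$ lies in $H^0(I)$.

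\noindent{\rm(3)} If\/ $\Theta$ has no subbundle of positive degree, then $O$ is a point.
\end{lemma}

The hypothesis is automatic when $P$ has finitely many orbits on $W$. Part (3) is akin to the
argument for the Grauert--M\"ulich theorem~\cite[Ch.~3]{HL}.

\begin{proof}
Choose $z$ so that $\{z\}\times X$ meets the open set. At all but finitely many $x\in X$, the
fibre of $I$ is then the tangent space to $O$, and $\tau$ takes values in $O$ near $(z,x)$.

Take a small holomorphic arc $\Delta$ through $z$, and cover $X$ by discs $U_i$ so that
$\mathcal F$ is trivial on each $\Delta\times U_i$. Differentiating the transition functions
along $\Delta$ gives a cocycle $(a_{ij})$ representing the Kodaira--Spencer class.
Differentiating $\tau$ in the $i$th trivialization gives a section $t_i$ of $\Theta$ over
$U_i$, and
\begin{equation}\label{Eq:cocycle}
  t_i-t_j\ =\ \rho(a_{ij})\,.
\end{equation}
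The vector $t_i(x)$ is tangent to $O$ for all but finitely many $x$. As $I$ is saturated,
$t_i$ is a section of $I$. If $\mathcal F$ is constant along $\Delta$, we may use constant
trivializations, and this proves (2).

By~\eqref{Eq:cocycle}, every Kodaira--Spencer class maps to zero in $H^1(I)$. The family is
complete, so the map $H^1(\mathcal F_z(\fp))\to H^1(I)$ is zero. It is also surjective, since
$\rho$ maps generically onto $I$ and $X$ is a curve. This proves (1).

If $I\neq0$, then (1) and~\eqref{Eq:slopes} show that $I$ has slope at least $g-1>0$. So in
(3) we have $I=0$, and the connected orbit $O$ has dimension zero.
\end{proof}

\subsection{The inequalities}

Let $Z$ be any component of the smooth scheme $M^\circ\times_{Y^\circ}M^\circ$. Its points are
pairs $(\sigma,\sigma')$ of reductions of the same bundle. Both projections $Z\to M$ are
smooth, so $\sigma$ and $\sigma'$ each form a complete family of $P$-bundles over $Z$.

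View $\sigma'$ as a section of $\sigma(G/P)$. By the Bruhat decomposition, it takes values in
a single orbit $PwP/P$ on a dense open subset of $Z\times X$.

\begin{proposition}\label{P:pair}
The subspace $\fp+\Ad_w\fp$ is the Lie algebra of a parabolic subgroup $Q\supseteq P$, and
$\codim Y=-\chi_Q(d)$.
\end{proposition}

\begin{proof}
Let $(\sigma,\sigma')\in Z$ be general. Let $A\subset T_\sigma$ be the saturation of the image
of $\sigma'(\fp)\to\ad E\to T_\sigma$, and put $N:=T_\sigma/A$.

Apply Lemma~\ref{L:orbit} to the family $\sigma'$, with $W=G/P$ and $\tau=\sigma$. Here
$\Theta=T_\sigma$ and $I=A$, so part (1) gives $H^1(A)=0$. The fibre of $M^\circ\to Y^\circ$
through $\sigma$ is smooth, with tangent space $H^0(T_\sigma)$. Moving $\sigma$ in this fibre
with $\sigma'$ fixed keeps the pair in $Z$. So part (2) gives $H^0(A)=H^0(T_\sigma)$. The long
exact sequence of $0\to A\to T_\sigma\to N\to0$ now yields
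\begin{equation}\label{Eq:N}
  H^0(N)=0\qquad\mbox{and}\qquad H^1(N)\cong H^1(T_\sigma)\,.
\end{equation}

We claim that $U:=(\fp+\Ad_w\fp)/\fp$ is a $P$-stable subspace of $\fg/\fp$. The rank of $A$
is $\dim U$, so this is clear if $A$ or $N$ is zero. Suppose that neither is. After shrinking
$Z$, the bundles $A$ form a subbundle over $Z\times X$. (Saturate the image over $Z\times X$.
The quotient is locally free outside a set of codimension at least two, and this set does not
dominate $Z$.) Thus $A$ is a section of $\sigma(W)$, where now $W$ is the Grassmannian of
subspaces of $\fg/\fp$ of dimension $\dim U$. On a dense open set this section takes values in
the single orbit $P\cdot U$.

Apply Lemma~\ref{L:orbit} again, to the family $\sigma$ and this section. Now
$\Theta=\Hom(A,N)$. Since $H^1(A)=0$ and $H^0(N)=0$, we obtain from~\eqref{Eq:slopes}
and~\eqref{Eq:tensor} that
\[
  \mu_{\max}(\Theta)\ \leq\ (g-1)-(g-1)\ =\ 0\,.
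\]
By part (3), the orbit $P\cdot U$ is a point, as claimed.

The claim gives $[\fp,\Ad_w\fp]\subset\fp+\Ad_w\fp$. Hence this sum of two subalgebras is a
subalgebra. It contains $\fp$, so it is the Lie algebra $\fq$ of a parabolic subgroup
$Q\supseteq P$. The subbundles $A$ and $\sigma(\fq/\fp)$ agree generically, and therefore
everywhere. So $N=\sigma(\fg/\fq)$, and by~\eqref{Eq:h1} and~\eqref{Eq:N},
\[
  \codim Y\ =\ h^1(N)-h^0(N)\ =\ -\chi_Q(d)\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T:main}$]
For every $Q\supseteq P$ the bundle $\sigma(\fg/\fq)$ is a quotient of $T_\sigma$, so
\[
  \codim Y\ =\ h^1(T_\sigma)\ \geq\ h^1(\sigma(\fg/\fq))\ \geq\ -\chi_Q(d)\,.
\]
Equality holds for some $Q$ by Proposition~\ref{P:pair}. This proves~\eqref{Eq:codim}.

Let $Q$ be maximal among the subgroups attaining the maximum. We have
$Y_P(d)\subset Y_Q(d)$. Both are irreducible, and by~\eqref{Eq:codim} they have the same
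codimension, so they are equal. For the uniqueness we may therefore replace $P$ by $Q$, and
assume that only $P$ attains the maximum. Proposition~\ref{P:pair} then gives
$\Ad_w\fp=\fp$ for every component $Z$. So $w\in P$, and $\sigma=\sigma'$ on $Z$. Thus $\pi$
is injective on $M^\circ$. The images of all components of $M$ have the same dimension, so the
components outside $M_Y$ have no point over a general point of $Y$.
\end{proof}

Some condition on the genus is needed. On $\mathbb P^1$, subbundles of rank $2$ and degree $1$
in a bundle of rank $4$ and degree $0$ have expected dimension zero. The general such bundle
is trivial and has none.

\subsection{Stability and the Segre strata}

\begin{proof}[Proof of Theorem~$\ref{T:Lange}$]
The conditions are necessary by the definition of stability. For the converse, we first find a
suitable reduction of any bundle $E$ that is not stable.

If $\ad E$ is not semistable, then the part of its Harder--Narasimhan filtration with slopes
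$\geq0$ comes from a reduction $\sigma'$ to a proper parabolic subgroup~\cite[\S10]{AB}. For
this reduction $\mu_{\max}(T_{\sigma'})<0$. If $\ad E$ is semistable, then its quotients have
non-negative degree, so $E$ is semistable. As $E$ is not stable, it has a reduction $\sigma'$
to a maximal parabolic subgroup with $\deg T_{\sigma'}=0$. A quotient of $\ad E$ of degree
zero is semistable, so $\mu_{\max}(T_{\sigma'})=0$.

Suppose that a general member of $Y_P(d)$ is not stable. By openness, no member is. So the
bundle at each point of $M$ has a reduction $\sigma'$ to some proper parabolic subgroup
$P'\supseteq B$ with $\mu_{\max}(T_{\sigma'})\leq0$. This condition on $\sigma'$ is open, and
there are countably many choices of $P'$ and of the degree. Hence some irreducible family $Z$
of such pairs $(\sigma,\sigma')$ dominates a component of $M$. Shrink $Z$ so that it is smooth
over $M$.

Apply Lemma~\ref{L:orbit}(3) to the family $\sigma$, with $W=G/P'$ and $\tau=\sigma'$. It
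shows that $\sigma'$ is given by a point of $G/P'$ fixed by $P$. The stabilizer $Q'$ of this
point is a proper parabolic subgroup containing $P$, and
$\delta_{Q'}(d)=\deg T_{\sigma'}\leq0$. But $\delta_{Q'}$ is a positive combination of the
$\delta_Q$ for the maximal $Q\supseteq Q'$. So $\delta_Q(d)\leq0$ for one of these.

If a general member is not semistable, the same argument applies with strict inequalities.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{C:Segre}$]
In a family of bundles of finite type, the reductions with $\deg T_\sigma$ below a given bound
form a scheme of finite type, because the degrees of quotients of $\ad E$ are bounded below.
So only finitely many degrees $d$ occur among them. It follows that for a general bundle,
$s_P$ is the least value of $\delta_P$ on feasible degrees.

Under specialization, a section of $E/P$ degenerates to a section together with curves in the
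fibres. The relative anticanonical bundle has positive degree on such curves, so $s_P$ cannot
increase. This proves the first statement. For maximal $P$, Theorem~\ref{T:main} has just one
non-trivial inequality, which gives the value of $s_{\max}$.

Now let $\delta_P(d)=s<s_{\max}$. By Theorem~\ref{T:main}, $Y_P(d)$ has codimension
$(g-1)\dim G/P-s>0$, and the loci for smaller members of $R_c$ have larger codimension. So the
bundles with $s_P=s$, which all lie in $Y_P(d)$, include a dense open subset of it. Uniqueness
follows from Theorem~\ref{T:main}, and stability for $s>0$ from Theorem~\ref{T:Lange}.
\end{proof}

\subsection{Irreducibility}

We prove Theorem~\ref{T:irred}. By Theorem~\ref{T:main}, every component of $M$ dominates
$S$. So $Y^\circ$ is open in $S$, and the reductions of a general bundle form a non-empty
smooth scheme of pure dimension $\chi_P(d)$.

Suppose first that $P=B$. Let $\mathcal U\subset\Bun_G^c$ be the open image of $Y^\circ$, and
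let $\mathcal Z$ be the stack of triples $(E,\sigma,\sigma')$ with $E\in\mathcal U$ and both
reductions of degree $d$. The varieties $Z$ are smooth charts covering $\mathcal Z$. It is
enough to show that $\mathcal Z$ is irreducible. Indeed, the triples in which $\sigma$ and
$\sigma'$ lie in the same component of the space of reductions form a constructible set of
full dimension. If that space were reducible for general $E$, then the complementary set would
also have full dimension.

Since $\codim Y=0$, the subgroup in Proposition~\ref{P:pair} must be $Q=G$. So for a general
point of any $Z$, the section $\sigma'$ of $\sigma(G/B)$ lies in the open cell $Bw_0B/B$
outside a finite set $D\subset X$. Call the triple \emph{simple} if $\sigma'$ avoids the cells
of codimension at least two and meets those of codimension one transversally.

A general triple is simple. To see this, fix $x\in X$ and a vector in the fibre of
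$T_{\sigma'}$ at $x$. Extend it to a section $t_1$ on a small disc $U_1$ about $x$, and put
$t_2=0$ on $U_2=X-\{x\}$. The map $\rho\colon\sigma(\mathfrak b)\to T_{\sigma'}$ is surjective
on $U_1\cap U_2$, so we can solve~\eqref{Eq:cocycle} for $a_{12}$. This gives a first-order
deformation of the triple that moves $\sigma'(x)$ in the chosen direction, and it lifts to the
chart $Z$. Hence, after shrinking $Z$, the section $\sigma'$ over $Z\times X$ is transverse to
every cell. The preimage of a cell of codimension at least two does not dominate $Z$. The
preimage of a cell of codimension one is \'etale over a dense open subset of $Z$. This is what
we claimed.

Simple triples are described by the usual coordinates on Zastava spaces (see~\cite{BFGM}),
which we recall. Let $E_H$ be the $H$-bundle induced by $\sigma$. Over $X-D$, the section
$\sigma'$ identifies $\sigma$ with $E_H\times^HB$ in such a way that $\sigma'$ becomes the
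constant section $w_0B$. At a point $x\in D$ it meets the cell $Bs_\alpha w_0B/B$, for a
simple root $\alpha=\alpha_x$. The union of this cell and the open cell is the product of the
unipotent radical of the minimal parabolic subgroup $P_\alpha$ with the projective line
\[
  \{u_\alpha(f)w_0B\mid f\in\C\}\cup\{\infty\}\,,
\]
where $u_\alpha$ is the root subgroup. Transversality says that $f$ has a simple pole at $x$.
After a unipotent change of the local trivialization of $\sigma$, we therefore have
$\sigma'=u_\alpha(a/\zeta)w_0B$, where $\zeta$ is a local coordinate at $x$ and $a\neq0$. So
$\sigma$ is obtained from $E_H\times^HB$ by regluing at each $x\in D$ with
$u_\alpha(a/\zeta)$.

Thus the triple is determined by $E_H$, by the distinct points $x$ with their labels
$\alpha_x$, and by the polar parts $a/\zeta$. Each polar part is a non-zero vector in the
fibre at $x$ of the line bundle $\alpha_x(E_H)\otimes\mathcal O(x)$. Conversely, any such data
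give a triple. A computation in $SL(2)$ shows that the degree of $\sigma'$ is
$w_0(d-\sum_x\alpha_x^\vee)$. The simple coroots are linearly independent, so the condition
that this degree be $d$ fixes the number of points with each label. The data then form a torus
bundle over the product of $\Bun_H^d$ with a configuration space of $X$, and this stack is
irreducible. Its open substack where $E\in\mathcal U$ dominates $\mathcal Z$. So $\mathcal Z$
is irreducible, which settles the case $P=B$.

Now let $P$ be arbitrary, with Levi subgroup $L\supseteq H$. Lift $d$ to $e\in\pi_1(B)$, and
add to $e$ a large multiple of the sum of the simple coroots of $L$. This leaves
$\chi_Q(e)=\chi_Q(d)$ unchanged for $Q\supseteq P$, and makes $\chi_Q(e)$ as large as we wish
for every other parabolic subgroup $Q\supseteq B$. By the case just proved, the reductions to
$B$ of degree $e$ of a general $G$-bundle form an irreducible variety.

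The inequalities of Theorem~\ref{T:main} for $(L,B\cap L,e)$ are $\chi_Q(e)-\chi_P(e)\geq0$
for $B\subseteq Q\subseteq P$, and these hold as well. Reductions of a $P$-bundle to $B$ are
the same as reductions of the induced $L$-bundle to $B\cap L$, and $\Bun_P^d\to\Bun_L^d$ is
surjective. So the $P$-bundles in a dense open subset of $M$ have a reduction to $B$ of degree
$e$. The complement of this subset meets a general fibre of $\pi$ in dimension less than
$\chi_P(d)$. Hence that fibre is dominated by an irreducible variety, and it is
irreducible.\qed

\end{document}
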